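\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}

\title{A Cohomological Invariant of Degree Six for Adjoint $E_6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent Abstract.
Let $G$ be the complex simple group of adjoint type $E_6$. For a $G$-torsor over a field $F\supset\C$, lift its Tits class to an element $b$ of the Milnor group $K_2(F)$.
Theorem. The class of $b^3/9$ in $H^6(F,\Z/3)$ is a well-defined, non-zero cohomological invariant of $G$, and it vanishes on every torsor induced from a commutative subgroup of $G$.
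Thus the splitting principle for cohomological invariants fails for a simple algebraic group. We deduce that the motive of $BG$ is not mixed Tate. The same construction gives a negative answer to Noether's problem for the free group of class two and odd prime exponent on three generators.

\section{Introduction}

Let $G$ be a linear algebraic group over $\C$ and $m$ be a positive integer. A cohomological invariant of $G$ of degree $n$ modulo $m$ is a family of maps
\[
H^1(F,G)\longrightarrow H^n(F,\Z/m),
\]
one for each field $F\supset\C$, compatible with field extensions \cite{GMS}. We say that $G$ satisfies the \emph{splitting principle} if an invariant of $G$ is zero as soon as it vanishes on all torsors induced from finite abelian subgroups.

The orthogonal group satisfies this principle because quadratic forms can be diagonalized. A less obvious case is the following.

\begin{theorem}[Serre {\cite[Part I, Theorem 24.9]{GMS}}]
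Every symmetric group satisfies the splitting principle.
\end{theorem}

The principle is the usual tool for classifying invariants. It holds for $SO_n$, $G_2$ and $F_4$, for $PGL_p$ with $p$ prime, and for the invariants of $E_8$ modulo $5$ (see \cite{GMS,Ga}). It fails for the finite groups of Saltman and Bogomolov \cite{Sa,Bo}. As far as we know, it has remained undecided whether it holds for all simple algebraic groups. We show that it does not.

Let $G$ be of adjoint type $E_6$. Its simply connected cover $\widetilde G$ has center $\Z/3$, so a $G$-torsor $\xi$ has a Tits class $t(\xi)\in H^2(F,\Z/3)$. By results of Blinstein and Merkurjev \cite{BM,Me2}, the constants and $t$ span all invariants of $G$ modulo $3$ of degree at most $3$. We fix a compatible system of roots of unity, and use the norm residue theorem \cite{Vo} to identify $H^n(F,\Z/m)$ with $K_n(F)/m$, where $K_n$ denotes Milnor $K$-theory.

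\begin{theorem}\label{thmain}
Let $G$ be the complex simple group of adjoint type $E_6$. Let $\xi$ be a $G$-torsor over a field $F\supset\C$, and $b\in K_2(F)$ be a lift of $t(\xi)$.

{\rm (i)} There is $c\in K_6(F)$ with $b^3=9c$. The class $\phi(\xi)$ of $c$ in $K_6(F)/3$ depends only on $\xi$, and $\phi$ is a cohomological invariant of $G$.

{\rm (ii)} We have $\phi(\xi)=0$ if $\xi$ is induced from a commutative algebraic subgroup of $G$, or if $F=\C((s_1))\cdots((s_r))$.

{\rm (iii)} The invariant $\phi$ is not zero.

In particular, $G$ does not satisfy the splitting principle.
\end{theorem}

Theorem \ref{thmain} is proved in Section \ref{se2}. The definition of $\phi$ is a variant of the divided powers in Milnor $K$-theory used by Kahn \cite{Kah} and studied by Vial \cite{Vi}; the relation $t^2=0$ permits one more division by $3$. The main point is (iii). By (ii), the usual test fields, namely iterated Laurent series fields, cannot detect $\phi$. We use instead a field with a $3$-adic valuation and a wildly ramified torsor over it. The invariant $\phi$ has non-zero residues, so the theorem does not decide whether the classifying space of $G$ is stably rational.

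In Section \ref{se3} the same test fields are applied to Noether's problem. For every odd prime $p$, we obtain a non-zero unramified class of degree $3$ for the free group of class two and exponent $p$ on three generators (Theorem \ref{thnoether}). Earlier counterexamples using unramified cohomology of degree $3$ were found by Peyre \cite{Pe} and by Hoshi, Kang and Yamasaki \cite{HKY}, by different methods.

Totaro \cite{To} studied when the motive of a classifying space is mixed Tate, and found finite groups for which it is not. In Section \ref{se4} we use $\phi$ to show that it is not mixed Tate for the adjoint group of type $E_6$.

\section{Proof of Theorem \ref{thmain}}\label{se2}

We begin with two known results. All fields of characteristic zero below contain $\C$. Since $-1$ is then divisible and $\{x,x\}=\{x,-1\}$, symbols are alternating modulo every positive integer.

\begin{theorem}[Rost and Voevodsky \cite{Vo}]\label{thRV}
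The norm residue map $K_n(F)/m\to H^n(F,\Z/m)$ is an isomorphism. Consequently, for a prime $p$, an integer $r\geq1$ and $x\in K_n(F)$,
\begin{equation}\label{cancel}
px\in p^{r+1}K_n(F)\quad\Longrightarrow\quad x\in p^rK_n(F).
\end{equation}
\end{theorem}

Indeed, $H^{n-1}(F,\Z/p^{r+1})\to H^{n-1}(F,\Z/p)$ is surjective. Hence $H^n(F,\Z/p^r)\to H^n(F,\Z/p^{r+1})$ is injective, which is \eqref{cancel}.

\begin{theorem}[Merkurjev and Suslin {\cite[Theorem 12.2]{MS}}]\label{thMS}
Let $p$ be a prime, $a,b,c\in F^\times$, and $D$ be the symbol algebra $(a,b)$ of degree $p$. Then $\{a,b,c\}\in pK_3(F)$ if and only if $c$ is a reduced norm from $D$.
\end{theorem}

Next we construct the test fields. Let $p$ be an odd prime. By means of a field isomorphism $\C\cong\overline{\mathbb{Q}}_p$, give $\C$ a valuation $v$ with $v(p)=1$. Let $L_p$ be the completion of $\C(y_1,y_2,y_3)$ for the Gauss extension of $v$. Write $\cO$ for its valuation ring and
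\[
\kappa=\overline{\mathbb{F}}_p(\bar y_1,\bar y_2,\bar y_3)
\]
for its residue field.

The following lemma is a special case of the description of the unit filtration due to Kato and to Bloch and Kato \cite{Kat,BK}, except that our valuation is not discrete. We include a direct proof.

\begin{lemma}\label{lemnorm}
Let $a,b,f\in\cO^\times$ have residues $\bar y_1\bar y_2$, $\bar y_1$, $\bar y_1\bar y_2\bar y_3$ respectively. Let $\varepsilon\in\C$ satisfy $0<v(\varepsilon)<p/(p-1)$. Then
\[
\{1+\varepsilon f,a,b\}\notin pK_3(L_p).
\]
\end{lemma}

\begin{proof}
Let $D=(a,b)$ have the standard generators $i,j$, and put $R:=\bigoplus_{0\leq r,s<p}\cO\, i^rj^s$. The $p$-th roots of unity reduce to $1$, so the reduction of $R$ modulo the maximal ideal of $\cO$ is the field $\kappa(\bar a^{1/p},\bar b^{1/p})$. Every non-zero element of $D$ has the form $\lambda z$ with $\lambda\in L_p^\times$, $z\in R$ and $\bar z\neq0$.

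For $z\in R$, let $e_1(z),\ldots,e_p(z)=\Nrd(z)$ be the elementary symmetric functions of the roots of its reduced characteristic polynomial. Since $\Trd(R)=p\cO$, Newton's identities give $e_l(z)\in p\cO$ for $1\leq l<p$. By the Cayley--Hamilton theorem, $\Nrd(z)$ lies in $\cO$ and has residue
\[
\bar z^{\,p}\in\kappa^p(\bar a,\bar b)=\overline{\mathbb{F}}_p(\bar y_1,\bar y_2,\bar y_3^{\,p}).
\]

Suppose that $1+\varepsilon f=\Nrd(d)$. The preceding remarks show that $d\in R$ and $\bar d^{\,p}=1$, whence $\bar d=1$. Write $d=1+\lambda z$ with $v(\lambda)>0$, $z\in R$ and $\bar z\neq0$. Then
\[
\varepsilon f=\lambda^p\Nrd(z)+r,\qquad v(r)\geq1+v(\lambda).
\]
If $v(\lambda)\geq1/(p-1)$, the right side has valuation at least $p/(p-1)$, contrary to the hypothesis. Otherwise $v(r)>pv(\lambda)$. As $\varepsilon$ is a $p$-th power in $\C$, division by $\varepsilon$ and reduction give $\bar f\in\kappa^p(\bar a,\bar b)$, which is false. Thus $1+\varepsilon f$ is not a reduced norm, and Theorem \ref{thMS} applies.
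\end{proof}

\begin{lemma}\label{lemtriple}
There are $x_1,x_2,x_3\in L_p^\times$ such that
\[
\{x_i,x_j\}\in pK_2(L_p)\ \text{ for all } i,j,\qquad
\{x_1,x_2,x_3\}\notin p^2K_3(L_p).
\]
\end{lemma}

\begin{proof}
Put $d=a(1-c)$, so that $1-d=(1-a)\bigl(1+ac/(1-a)\bigr)$. Expanding the relation $\{1-d,d\}=0$ gives the familiar identity
\begin{equation}\label{steinberg}
\{1-a,1-c\}=-\Bigl\{1+\frac{ac}{1-a},\ a(1-c)\Bigr\}.
\end{equation}

Because $p>2$, we may choose $\theta\in\C$ with
\[
\frac{p}{2(p-1)}<v(\theta)<\frac{2p-1}{3(p-1)}.
\]
Define $a_i:=\theta y_i$ and $x_i:=1-a_i$.

If $v(\delta)>p/(p-1)$, the binomial series for $(1+\delta)^{1/p}$ converges in $L_p$. Its sum is $1+u\delta/p$ for a unit $u$ with $\bar u=1$. This applies to $\delta=a_ia_j/x_i$, so \eqref{steinberg} gives $\{x_i,x_j\}\in pK_2(L_p)$. In particular,
\[
\{x_1,x_2\}=-p\{1-a',\,a_1x_2\},\qquad a'=-\frac{\theta^2}{p}\,y',
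\]
where $y'$ is a unit with residue $\bar y_1\bar y_2$. Note that $v(a')>0$. A second use of \eqref{steinberg} yields
\[
\{x_1,x_2,x_3\}=p\{1-a',\,x_3,\,a_1x_2\}=-pw,
\]
where
\[
w:=\Bigl\{1+\frac{a'a_3}{1-a'},\ a'x_3,\ a_1x_2\Bigr\}.
\]
Elements of $\C^\times$ are $p$-th powers, so modulo $p$ we have
\[
w\equiv\{1+\varepsilon f,\ y'x_3,\ y_1x_2\},\qquad
\varepsilon:=-\frac{\theta^3}{p},\quad f:=\frac{y'y_3}{1-a'}.
\]
Here $0<v(\varepsilon)=3v(\theta)-1<p/(p-1)$. Lemma \ref{lemnorm} shows that $w\notin pK_3(L_p)$. Hence $pw\notin p^2K_3(L_p)$ by \eqref{cancel}.
\end{proof}

Let $\Gamma_p$ be the free group of class two and exponent $p$ on three generators. It has order $p^6$ and abelianization $(\Z/p)^3$. Killing one generator gives the Heisenberg group of order $p^3$. The group $\Gamma_p$ is the fiber product of the three resulting central extensions of $(\Z/p)^3$. A pair of characters lifts to the Heisenberg group exactly when its cup product is zero. Therefore the Kummer characters of $x_1,x_2,x_3\in F^\times$ lift to a continuous homomorphism $\Gal(\overline F/F)\to\Gamma_p$ if and only if
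\begin{equation}\label{lift}
\{x_i,x_j\}\in pK_2(F)\quad\text{for all }i,j.
\end{equation}

We shall use the following model of $\widetilde G$ (see \cite[Section 7.3]{SV}). It is the group of linear automorphisms of $M_3(\C)^{\oplus3}$ which preserve the cubic form
\[
\det A_1+\det A_2+\det A_3-\operatorname{tr}(A_1A_2A_3).
\]
The group $SL_3^3$ maps to $\widetilde G$ by
\begin{equation}\label{action}
(h_1,h_2,h_3)(A_1,A_2,A_3)=(h_2A_1h_3^{-1},\,h_3A_2h_1^{-1},\,h_1A_3h_2^{-1}),
\end{equation}
with kernel the diagonal $\mu_3$. We denote elements of the image by triples. The map $\pi(A_1,A_2,A_3):=(A_2,A_3,A_1)$ also belongs to $\widetilde G$, and
\[
\pi(h_1,h_2,h_3)\pi^{-1}=(h_2,h_3,h_1).
\]
Let $\omega$ be a primitive cube root of unity. The center of $\widetilde G$ is generated by $z:=(1,\omega,\omega^2)$, and we use $z$ to identify it with $\Z/3$.

The elements in the next lemma generate the well-known subgroup attached to the Jordan subgroup $(\Z/3)^3$ of $G$ \cite{Al}.

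\begin{lemma}\label{lemgroup}
There are elements $g_i,u_i\in\widetilde G$ of order $3$, for $1\leq i\leq3$, such that the $u_i$ commute with one another and
\begin{gather*}
[g_i,u_j]=z^{\delta_{ij}},\\
[g_1,g_2]=u_3^{-1},\qquad [g_2,g_3]=u_1^{-1},\qquad [g_3,g_1]=u_2^{-1}.
\end{gather*}
In particular, the images of $g_1,g_2,g_3$ define a homomorphism $\Gamma_3\to G$.
\end{lemma}

\begin{proof}
Let $X=\operatorname{diag}(1,\omega,\omega^2)$, and let $Y$ be the cyclic permutation matrix with $[X,Y]=XYX^{-1}Y^{-1}=\omega$. Define
\begin{align*}
g_1&:=(1,X,X^2), & g_2&:=(1,Y,Y^2), & g_3&:=\pi,\\
u_1&:=(Y,Y,Y), & u_2&:=(X^{-1},X^{-1},X^{-1}), & u_3&:=(\omega,1,1).
\end{align*}
Since $(\omega,\omega,\omega)=1$, the $u_i$ commute. We find
\[
[g_1,u_1]=[g_2,u_2]=z,\qquad [g_3,u_3]=(\omega^{-1},1,\omega)=z,
\]
and $g_i$ commutes with $u_j$ for $i\neq j$. Finally,
\[
[g_1,g_2]=(1,\omega,\omega),\quad [g_3,g_1]=(X,X,X),\quad [g_3,g_2]=(Y,Y,Y).\qedhere
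\]
\end{proof}

\medskip
\noindent\textbf{Proof of Theorem \ref{thmain} (i).}

\medskip
Step 1. We show that $t(\xi)^2=0$.

This comes from a congruence which is known in gauge theory as the fractional part of the instanton number (see \cite{Wi}). Consider the topological fibration
\[
B\widetilde G\longrightarrow BG\longrightarrow K(\Z/3,2),
\]
and let $\iota\in H^2(BG,\Z/3)$ be the pull-back of the fundamental class. The fiber is $3$-connected, and $H^4(K(\Z/3,2),\Z/3)$ is spanned by the square of the fundamental class. By the Serre spectral sequence, $\iota^2$ spans the kernel of
\[
H^4(BG,\Z/3)\longrightarrow H^4(B\widetilde G,\Z/3).
\]

Let $c_2$ be the second Chern class of the adjoint representation. This representation has Dynkin index $24$, so $c_2$ restricts to $24$ times a generator of $H^4(B\widetilde G,\Z)$. Thus $c_2$ modulo $3$ lies in the above kernel. On the other hand, a minuscule cocharacter $\Gm\to G$ acts on the Lie algebra with the non-zero weights $1$ and $-1$, each of multiplicity $16$. So $c_2$ pulls back to $\pm16$ times a generator of $H^4(B\Gm,\Z)$, and it is not zero modulo $3$. Hence
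\[
\iota^2\equiv\pm c_2\pmod 3.
\]

The torsor $\xi$ is pulled back from a torsor over a smooth complex variety. After shrinking the variety, the adjoint vector bundle is trivial. The congruence and the comparison of singular with \'etale cohomology give $t(\xi)^2=0$.

\medskip
Step 2. By Step 1, $b^2\in3K_4(F)$. For $d\in K_2(F)$ we have
\[
(b+3d)^3=b^3+9b^2d+27(bd^2+d^3)\equiv b^3\pmod{27}.
\]
Therefore the class $\Phi(\xi)$ of $b^3$ in $K_6(F)/27$ depends only on $\xi$, and it is compatible with field extensions. The square of a symbol is zero modulo $27$. It follows that
\begin{equation}\label{twosymbols}
\Phi(\xi)=0\quad\text{if $t(\xi)$ is a sum of at most two symbols.}
\end{equation}

\medskip
Step 3. We show that $3\Phi(\xi)=0$.

Let $H\subset G$ be the image of $SL_3^3$. Let $T$ be a maximal torus of $H$; it is also a maximal torus of $G$. The twist of $G$ by $\xi$ has a maximal torus defined over $F$, so $\xi$ is induced from an $N_G(T)$-torsor $\eta$. Since
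\[
[N_G(T):N_H(T)]=51840/216=240,
\]
the quotient $\eta/N_H(T)$ is the spectrum of an \'etale $F$-algebra of degree $240$. Over each field factor $E$ of this algebra, $\xi$ is induced from $H$.

The map $H\to PGL_3^3$ then provides central simple $E$-algebras $B_1,B_2,B_3$ of degree $3$. The center of $\widetilde G$ acts faithfully on the first summand in \eqref{action}, and therefore $t(\xi_E)=\pm([B_2]-[B_3])$. Algebras of degree $3$ are cyclic by Wedderburn's theorem. Thus $\Phi(\xi_E)=0$ by \eqref{twosymbols}. Taking norms gives $240\,\Phi(\xi)=0$, and hence $3\Phi(\xi)=0$.

By \eqref{cancel}, we conclude that $b^3=9c$ for some $c$, and that $\Phi(\xi)$ determines $c$ modulo $3$. Note also that $\phi(\xi)=0$ if and only if $\Phi(\xi)=0$. \qed

\bigskip
\noindent\textbf{Proof of Theorem \ref{thmain} (ii).}

\medskip
We use the fact that an element $\beta\in\bigwedge^2\mathbb{F}_3^{\,r}$ with $\beta\wedge\beta=0$ is decomposable.

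\medskip
Case 1. $F=\C((s_1))\cdots((s_r))$.

The ring $K_*(F)/3$ is the exterior algebra on $\{s_1\},\ldots,\{s_r\}$. Since $t(\xi)^2=0$, the class $t(\xi)$ is a symbol. Apply \eqref{twosymbols}.

\medskip
Case 2. $\xi$ is induced from a commutative subgroup $A$.

The group $A$ is the product of a vector group, a split torus and a finite group. The first two factors have no non-trivial torsors over $F$, so we may assume that $A=\mu_{n_1}\times\cdots\times\mu_{n_r}$. An $A$-torsor is given by elements $a_1,\ldots,a_r\in F^\times$.

The group $H^2(A,\Z/3)$ is spanned by cup products of characters and by reductions of first Chern classes. The latter pull back to zero over every field, by Hilbert's Theorem 90. Hence
\[
t(\xi)=\sum_{i<j}m_{ij}\{a_i,a_j\},
\]
with $m_{ij}\in\mathbb{F}_3$ independent of the field and of the torsor. Taking $a_i=s_i$ as in Case 1, we see that the bivector $(m_{ij})$ is decomposable. Thus $t(\xi)$ is a symbol for every $A$-torsor, and \eqref{twosymbols} applies again. \qed

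\bigskip
\noindent\textbf{Proof of Theorem \ref{thmain} (iii).}

\medskip
Step 1. Put $L=L_3$. Take $x_1,x_2,x_3\in L^\times$ as in Lemma \ref{lemtriple}, and let $\chi_1,\chi_2,\chi_3$ be their Kummer characters. By \eqref{lift}, these characters lift to $\Gamma_3$. Composing with the map of Lemma \ref{lemgroup}, we get a homomorphism $\rho_0:\Gal(\overline L/L)\to G(\C)$ with finite image. Choose a locally constant lift $\widetilde\rho_0$ with values in $\widetilde G(\C)$. Lemma \ref{lemgroup} gives
\begin{equation}\label{comm}
[\widetilde\rho_0(\sigma),u_i]=z^{\chi_i(\sigma)}.
\end{equation}
Let $b_0\in K_2(L)$ be a lift of the Tits class of $\rho_0$.

\medskip
Step 2. Let $F=L(s_1,s_2,s_3)$, and let $\tau_i$ be the Kummer character of $s_i$. For $\sigma\in\Gal(\overline F/F)$, define
\[
U(\sigma):=u_1^{\tau_1(\sigma)}u_2^{\tau_2(\sigma)}u_3^{\tau_3(\sigma)},\qquad
\widetilde\rho(\sigma):=\widetilde\rho_0(\sigma)U(\sigma).
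\]
The map $U$ is a homomorphism. By \eqref{comm}, the image of $\widetilde\rho$ in $G(\C)$ is a homomorphism as well, so it defines a $G$-torsor $\xi$ over $F$. Moreover,
\[
\widetilde\rho(\sigma)\widetilde\rho(\sigma')\widetilde\rho(\sigma\sigma')^{-1}
=\widetilde\rho_0(\sigma)\widetilde\rho_0(\sigma')\widetilde\rho_0(\sigma\sigma')^{-1}\,
z^{-\sum_i\tau_i(\sigma)\chi_i(\sigma')}.
\]
Since $-\tau_i\cup\chi_i=\chi_i\cup\tau_i$, a lift of $t(\xi)$ is
\[
b=b_0+\{x_1,s_1\}+\{x_2,s_2\}+\{x_3,s_3\}.
\]

\medskip
Step 3. Apply to $b^3$ the residues at $s_3=0$, $s_2=0$ and $s_1=0$ in succession. The only term of $b^3$ involving all three variables is
\[
6\{x_1,s_1,x_2,s_2,x_3,s_3\}.
\]
Hence the result is $\pm6\{x_1,x_2,x_3\}\in K_3(L)$. If this element were divisible by $27$, then $\{x_1,x_2,x_3\}$ would be divisible by $9$, by \eqref{cancel}. This contradicts Lemma \ref{lemtriple}. Thus $\Phi(\xi)\neq0$, and so $\phi(\xi)\neq0$. \qed

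\section{Unramified cohomology: an application to Noether's problem}\label{se3}

In this section $p$ is any odd prime. The residue computed at the end of Section \ref{se2} is, up to a factor, the symbol $\{x_1,x_2,x_3\}$. We show that this symbol defines an unramified invariant of $\Gamma_p$.

\begin{theorem}\label{thnoether}
Let $V$ be a faithful complex representation of $\Gamma_p$, and $E=\C(V)^{\Gamma_p}$. Then $H^3_{\mathrm{nr}}(E/\C,\Z/p^2)\neq0$. In particular, $E$ is neither retract rational nor stably rational over $\C$.
\end{theorem}

\begin{proof}
Step 1. A $\Gamma_p$-torsor $\eta$ over $F$ determines $x_1,x_2,x_3\in F^\times$ up to $p$-th powers, and these elements satisfy \eqref{lift}. Define
\[
\psi(\eta):=\{x_1,x_2,x_3\}\in K_3(F)/p^2.
\]
Replacing $x_1$ by $x_1c^p$ changes the symbol by $p\{c,x_2,x_3\}$, which lies in $p^2K_3(F)$. The same holds for $x_2$ and $x_3$. Thus $\psi$ is a cohomological invariant of $\Gamma_p$, and it is non-zero by Lemma \ref{lemtriple}.

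The torsor $\C(V)/E$ is versal, so $\psi$ does not vanish on it \cite[Part I, Theorem 12.3]{GMS}. From now on, $x_1,x_2,x_3\in E^\times$ are the elements attached to this torsor.

\medskip
Step 2. Let $\nu$ be a discrete valuation of $E$ which is trivial on $\C$. A monomial substitution in $SL_3(\Z)$ preserves both the condition \eqref{lift} and the class of $\{x_1,x_2,x_3\}$ modulo $p^2$. We may therefore assume that $\nu(x_2)=\nu(x_3)=0$. With $m=\nu(x_1)$, the residue of this class is
\[
\pm m\{\bar x_2,\bar x_3\}.
\]

Suppose that $p\mid m$. Specializing the relation $\{x_2,x_3\}\in pK_2(E)$ shows that $\{\bar x_2,\bar x_3\}$ is divisible by $p$. So the residue is zero modulo $p^2$.

Suppose that $p\nmid m$. The residues of $\{x_1,x_2\}$ and $\{x_1,x_3\}$ vanish modulo $p$, so both $\bar x_2$ and $\bar x_3$ are $p$-th powers. Again the residue is zero modulo $p^2$.

Thus $\{x_1,x_2,x_3\}$ is a non-zero unramified class. A retract rational extension of $\C$ has no such class \cite[Theorem 2.11 and Proposition 2.15]{Me1}.
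\end{proof}

\section{Using the invariant to study the motive of $BG$}\label{se4}

Let $G$ again be of adjoint type $E_6$, and put $\Lambda=\Z/3$. We work in Voevodsky's category $DM(\C,\Lambda)$ of motives, which admits arbitrary direct sums. An object is \emph{mixed Tate} if it lies in the localizing subcategory generated by the objects $\Lambda(j)$, $j\in\Z$.

Let $U$ be a non-empty invariant open subset of a representation of $G$, such that $U\to Y=U/G$ is a $G$-torsor over a variety $Y$. The motive $M(BG)$ is a homotopy colimit of motives $M(Y)$ of this kind (see \cite{To}).

\begin{theorem}\label{thmotive}
Neither $M(BG)$ nor any of the motives $M(Y)$ is mixed Tate.
\end{theorem}

We use the homotopy $t$-structure on $DM(\C,\Lambda)$, whose heart is the category of cycle modules \cite{De}. Its non-negative part $DM_{\geq0}$ contains the objects $M(Y)$ and $\Lambda(j)[j]$. Put
\[
\pi_i(N):=\bigoplus_{j\in\Z}\Hom\bigl(\Lambda(j)[j+i],N\bigr).
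\]
Then $\pi_i(N)=0$ for $N\in DM_{\geq0}$ and $i<0$. Milnor $K$-theory modulo $3$ gives an object $\mathbf K$ of the heart such that, for every smooth variety $Z$,
\[
\Hom(M(Z),\mathbf K)=H^0(Z,\mathcal K_6/3),
\]
and
\[
\Hom(\Lambda(j)[j],\mathbf K)=K_{6-j}(\C)/3.
\]
The last group is zero unless $j=6$.

\begin{proof}[Proof of Theorem \ref{thmotive}]
Step 1. By \cite[Part I, \S\S11--12]{GMS} and Theorem \ref{thmain} (iii), the invariant $\phi$ defines a non-zero section of $\mathcal K_6/3$ on $Y$. Its value at a point $y$ is $\phi(U_y)$, where $U_y$ is the fiber of $U\to Y$. Let $f:M(Y)\to\mathbf K$ be the corresponding non-zero morphism.

We claim that $f\alpha=0$ for every $\alpha:\Lambda(j)[j]\to M(Y)$. Only the case $j=6$ needs proof. Since $\Lambda(6)[6]$ is a direct summand of $M(\Gm^6)$, it suffices to treat morphisms $\alpha:M(\Gm^6)\to M(Y)$. Then
\[
f\alpha\in H^0(\Gm^6,\mathcal K_6/3)=\Lambda\cdot\{s_1,\ldots,s_6\}.
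\]
Over $E=\C(s_1,\ldots,s_6)$, the morphism $\alpha$ is represented by a zero-cycle $\sum n_y[y]$ on $Y_E$, and
\[
(f\alpha)_E=\sum n_y\,N_{E(y)/E}\bigl(\phi(U_y)\bigr).
\]
Extend scalars to $\widehat E=\C((s_1))\cdots((s_6))$. Every finite extension of $\widehat E$ is again an iterated Laurent series field over $\C$, so the sum becomes zero by Theorem \ref{thmain} (ii). The symbol $\{s_1,\ldots,s_6\}$ stays non-zero over $\widehat E$. Hence $f\alpha=0$.

The morphisms $f$ for the various $Y$ are compatible, and the objects $\Lambda(j)[j]$ are compact. So we also obtain a non-zero morphism $f:M(BG)\to\mathbf K$ with the same property.

\medskip
Step 2. Let $N_0$ be $M(Y)$ or $M(BG)$, and suppose that it is mixed Tate. We apply cellular approximation (cf.\ \cite{DI}). Given $N_i$, choose a direct sum $P_i$ of objects $\Lambda(j)[j+i]$ and a map $P_i\to N_i$ which is surjective on $\pi_i$. Let $N_{i+1}$ be its cone. By induction, $\pi_l(N_i)=0$ for $l<i$. Thus $N_\infty:=\operatorname{hocolim}N_i$ is a mixed Tate object all of whose groups $\pi_l$ vanish, and so $N_\infty=0$.

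By Step 1, $f$ vanishes on $P_0$, and therefore extends to $N_1$. For $i\geq1$ we have $P_i\in DM_{\geq1}$, whence $\Hom(P_i,\mathbf K)=0$. So $f$ extends successively to every $N_i$, and then to $N_\infty=0$. This forces $f=0$, a contradiction.
\end{proof}

\begin{thebibliography}{GMS}

\bibitem[Al]{Al} A. V. Alekseevskii, \textit{Finite commutative Jordan subgroups of complex simple Lie groups}, Funct. Anal. Appl. 8 (1974), 277--279.

\bibitem[BM]{BM} S. Blinstein and A. Merkurjev, \textit{Cohomological invariants of algebraic tori}, Algebra Number Theory 7 (2013), 1643--1684.

\bibitem[BK]{BK} S. Bloch and K. Kato, \textit{$p$-adic \'etale cohomology}, Publ. Math. IH\'ES 63 (1986), 107--152.

\bibitem[Bo]{Bo} F. A. Bogomolov, \textit{The Brauer group of quotient spaces by linear group actions}, Math. USSR-Izv. 30 (1988), 455--485.

\bibitem[De]{De} F. D\'eglise, \textit{Modules homotopiques}, Doc. Math. 16 (2011), 411--455.

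\bibitem[DI]{DI} D. Dugger and D. C. Isaksen, \textit{Motivic cell structures}, Algebr. Geom. Topol. 5 (2005), 615--652.

\bibitem[Ga]{Ga} S. Garibaldi, \textit{Cohomological invariants: exceptional groups and spin groups}, Mem. Amer. Math. Soc. 200 (2009), no. 937.

\bibitem[GMS]{GMS} S. Garibaldi, A. Merkurjev and J.-P. Serre, \textit{Cohomological invariants in Galois cohomology}, Univ. Lecture Ser. 28, Amer. Math. Soc., 2003.

\bibitem[HKY]{HKY} A. Hoshi, M. Kang and A. Yamasaki, \textit{Degree three unramified cohomology groups and Noether's problem for groups of order $243$}, J. Algebra 544 (2020), 262--301.

\bibitem[Kah]{Kah} B. Kahn, \textit{Comparison of some field invariants}, J. Algebra 232 (2000), 485--492.

\bibitem[Kat]{Kat} K. Kato, \textit{Galois cohomology of complete discrete valuation fields}, in Algebraic $K$-theory, Part II, Lecture Notes in Math. 967, Springer, 1982, 215--238.

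\bibitem[Me1]{Me1} A. Merkurjev, \textit{Unramified elements in cycle modules}, J. London Math. Soc. 78 (2008), 51--64.

\bibitem[Me2]{Me2} A. Merkurjev, \textit{Degree three cohomological invariants of semisimple groups}, J. Eur. Math. Soc. 18 (2016), 657--680.

\bibitem[MS]{MS} A. S. Merkurjev and A. A. Suslin, \textit{$K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism}, Math. USSR-Izv. 21 (1983), 307--340.

\bibitem[Pe]{Pe} E. Peyre, \textit{Unramified cohomology of degree $3$ and Noether's problem}, Invent. Math. 171 (2008), 191--225.

\bibitem[Sa]{Sa} D. J. Saltman, \textit{Noether's problem over an algebraically closed field}, Invent. Math. 77 (1984), 71--84.

\bibitem[SV]{SV} T. A. Springer and F. D. Veldkamp, \textit{Octonions, Jordan algebras and exceptional groups}, Springer, 2000.

\bibitem[To]{To} B. Totaro, \textit{The motive of a classifying space}, Geom. Topol. 20 (2016), 2079--2133.

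\bibitem[Vi]{Vi} C. Vial, \textit{Operations in Milnor $K$-theory}, J. Pure Appl. Algebra 213 (2009), 1325--1345.

\bibitem[Vo]{Vo} V. Voevodsky, \textit{On motivic cohomology with $\Z/l$-coefficients}, Ann. of Math. 174 (2011), 401--438.

\bibitem[Wi]{Wi} E. Witten, \textit{Supersymmetric index in four-dimensional gauge theories}, Adv. Theor. Math. Phys. 5 (2001), 841--907.

\end{thebibliography}

\end{document}
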